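\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Notation}[Theorem]{Notation}

\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\cO}{\mathcal O}
\newcommand{\uH}{\underline H}
\newcommand{\ton}{\theta_{\mathrm{on}}}
\newcommand{\tout}{\theta_{\mathrm{out}}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{The Andersen filtration and a positive Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
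Soergel \cite{S3} proved that the layers of the Andersen filtration on the
maps from a Verma module to an indecomposable tilting module have
coefficients of Kazhdan--Lusztig polynomials as their dimensions. We give an
elementary proof, for arbitrary weights. A deformed regular Verma module has
a tilting resolution with Hermitian forms for which $dd^*+d^*d$ is central,
and the positivity of its eigenvalues determines the filtration. Only the
basic theory of category $\cO$ and linear algebra over $\C[[t]]$ are needed.
We do not use a hard Lefschetz theorem, the decomposition theorem, Soergel's
conjecture or the Kazhdan--Lusztig conjecture.
\end{abstract}

\section{Category $\cO$ over power series}

\begin{Remark}
This section collects standard material from \cite{GJ,F1,Hu}; for deformed
tilting modules see also \cite[\S\S2--3]{Ku}. None of it depends on the
positivity of the direction of deformation.

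Let $\mathfrak g$ be a complex semisimple Lie algebra with Borel subalgebra
$\mathfrak b$ and Cartan subalgebra $\mathfrak h\subset\mathfrak b$. Write
$\rho$ for the half sum of the positive roots and $(\;|\;)$ for the Killing
form on $\mathfrak h^*$. Put $A=\C[[t]]$ and $Q=\C((t))$. The category
$\cO_A$ consists of the finitely generated $\mathfrak g\otimes A$-modules
which are locally $\mathfrak b$-finite over $A$ and are sums of weight
spaces, where $H\in\mathfrak h$ acts by $\nu(H)+t\rho(H)$ in weight
$\nu\in\mathfrak h^*$. The objects killed by $t$ form $\cO$. The Verma
modules $\Delta(\nu)$ and their duals lift to objects $\Delta_A(\nu)$ and
$\nabla_A(\nu)$.

A weight $\nu$ is \emph{dominant}, resp.\ \emph{antidominant}, if
$\langle\nu+\rho,\alpha^\vee\rangle$ is never a negative, resp.\ positive,
integer for $\alpha>0$. By $W$ we always mean the integral Weyl group of the
weights under discussion, with its own simple reflections, length function
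$l$ and Bruhat order. The stabilizer of $\nu$ for the dot action is $W_\nu$.
\end{Remark}

\begin{Remark}\label{facts}
We shall use the following facts.
\begin{enumerate}
\item The blocks and projective covers of $\cO$ lift to $\cO_A$, and the
lifted projectives have $\Delta$-flags. The block of an antidominant $\omega$
has the simple objects $L(y\cdot\omega)$, $y\in W$. Each
$\Delta(y\cdot\omega)$ has socle $L(\omega)$, and this composition factor
occurs once. Over $Q$ the modules $\Delta_A(\nu)$ and $\nabla_A(\nu)$ become
isomorphic and simple, and modules with a $\Delta$- or $\nabla$-flag become
semisimple.

\item $\Ext^i(\Delta_A(\nu),\nabla_A(\nu'))$ vanishes unless $i=0$ and
$\nu=\nu'$. In that case it is free over $A$ on a map $\can$ which is
bijective in weight $\nu$. So homomorphisms from a module with $\Delta$-flag
to one with $\nabla$-flag form a free $A$-module, compatibly with reduction
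modulo $t$.

\item A \emph{tilting module} is a module with both flags. Tilting modules
form a Krull--Schmidt category and are determined by their Verma
multiplicities. The indecomposable ones are the lifts $K_A(\nu)$ of the
indecomposable tilting modules $K(\nu)\in\cO$. The highest weight $\nu$ has
multiplicity one, $\Delta_A(\nu)\hookrightarrow K_A(\nu)$ has a cokernel with
$\Delta$-flag, and $K_A(\nu)\twoheadrightarrow\nabla_A(\nu)$ has a kernel
with $\nabla$-flag.

\item Let $\mu,\omega$ be antidominant with integral difference, and $\mu$
regular. The translation functors $\ton$, from the block of $\mu$ to that of
$\omega$, and $\tout$, in the other direction, are exact and biadjoint and
preserve both kinds of flags. The functor $\ton$ sends $\Delta_A(y\cdot\mu)$
to $\Delta_A(y\cdot\omega)$, and likewise for $\nabla$. It sends
$L(y\cdot\mu)$ to $L(y\cdot\omega)$ if $y$ is shortest in $yW_\omega$, and to
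zero otherwise. The module $\tout\Delta_A(y\cdot\omega)$ has a flag in which
each $\Delta_A(z\cdot\mu)$ with $z\in yW_\omega$ occurs once, the highest as a
submodule. For each simple reflection $s\in W$ one can choose $\omega$ with
$W_\omega=\{e,s\}$, and we then put $\theta_s=\tout\ton$.
\end{enumerate}
\end{Remark}

\section{The Andersen filtration}

\begin{Definition}[\cite{An,S3}]
For a tilting module $M\in\cO_A$, composition defines the \emph{Andersen
pairing}
\[
\Hom(\Delta_A(\nu),M)\times\Hom(M,\nabla_A(\nu))\to A\cdot\can=A .
\]
Take the maps $\Delta_A(\nu)\to M$ which pair into $t^iA$ with everything.
Their reductions modulo $t$ form the step $F^i$ of the \emph{Andersen
filtration} on $\Hom(\Delta(\nu),M/tM)$. We put $\gr^i=F^i/F^{i+1}$.
\end{Definition}

\begin{Theorem}[Soergel]\label{main}
Let $\lambda\in\mathfrak h^*$ be dominant, let $w_0$ be the longest element
of its integral Weyl group $W$, and let $x,y\in W$ be longest in their cosets
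in $W/W_\lambda$. Write the Kazhdan--Lusztig polynomial as
$P_{y,x}=\sum_i h^i_{y,x}\,q^{(l(x)-l(y)-i)/2}$. Then
\[
\dim\gr^i\Hom\bigl(\Delta(w_0y\cdot\lambda),K(w_0x\cdot\lambda)\bigr)
=h^i_{y,x}.
\]
\end{Theorem}

\begin{Remark}\label{anti}
This covers all pairs of weights, as there are no maps between different
blocks. Conjugation by $w_0$ is an automorphism of the Coxeter system. So it
is equivalent to prove, for antidominant $\omega$ and for $x,y$ longest in
their cosets in $W/W_\omega$, that
$\dim\gr^i\Hom(\Delta(y\cdot\omega),K(x\cdot\omega))=h^i_{y,x}$. We do this
in Section \ref{res} for regular weights and in Section \ref{sing} in
general.
\end{Remark}

\begin{Remark}
The proof in \cite{S3} passes to equivariant intersection cohomology and
applies hard Lefschetz there. K\"ubel \cite{Ku} matched the Andersen
filtration with the Jantzen filtration, which Beilinson and Bernstein
\cite{BB} had determined by means of weights. The work closest to ours is the
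algebraic proof of Williamson \cite{Wi}, which builds on the proof of
Soergel's conjecture by Elias and Williamson \cite{EW}.

From \cite{EW,Wi} we take the idea of carrying signs through an induction on
the length, the forms on translated modules, and the use of Rouquier
complexes. Our notion of purity is an ungraded version of Williamson's local
Hodge--Riemann relations. In those papers the first differential of a
Rouquier complex factors a Lefschetz operator, which gives nondegeneracy. The
signs then require a separate argument deforming that operator, and in the
local case a theory of sheaves on $\mathbb P^1$. What is new here is to keep
an identity for $dd^*+d^*d$ on the whole complex. It gives nondegeneracy and
signs together (Proposition \ref{key}), and it survives the removal of
contractible summands (Step 3 of Theorem \ref{induction}).
\end{Remark}

\begin{Remark}
In \cite{S3} the filtration is also interpreted as a filtration by degree.
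This follows from the dimension formula. Suppose that the Andersen pairing is
the completion of a degree zero pairing of graded free $\C[t]$-modules, with
$\deg t=2$, both of graded rank $\sum_ih^i_{y,x}v^i$, as in the geometric
model of \cite{S3}. In suitable homogeneous bases, of degrees $a_r$ and
$b_r$, it is diagonal with entries $t^{k_r}$, where $2k_r=a_r+b_r$. By
Theorem \ref{main} the multisets $(a_r)$, $(b_r)$ and $(k_r)$ agree. Hence
$\sum(a_r-b_r)^2=\sum(2a_r^2+2b_r^2-4k_r^2)=0$, and $F^i$ is spanned by the
basis vectors of degree at least $i$.
\end{Remark}

\section{Translation and the structure functor}

\begin{Notation}
Until Section \ref{sing} we work in the block of a regular antidominant
weight $\mu$. We write $\Delta_y,\nabla_y,K_y$ for the deformed modules of
highest weight $y\cdot\mu$. Let $R$ be the real symmetric algebra on the real
span $\mathfrak h^*_{\mathbb R}$ of all roots. Let $A_y$ be the module $A$ on
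which $\nu\in\mathfrak h^*_{\mathbb R}$ acts by $t(y\nu|\rho)$. These
characters of $R$ are distinct for distinct $y\in W$.

Since $\mu+\rho$ is regular, the Harish-Chandra homomorphism identifies the
completed centre of $U(\mathfrak g)$, which acts on our block, with the
formal functions on $\mathfrak h^*$ at $\mu+\rho$. We let $\nu$ act as the
function $\xi\mapsto(\nu|\xi-\mu-\rho)$. Then $R$ acts naturally on all
objects. It acts on $\Delta_y$ and $\nabla_y$ as it does on $A_y$, because
their infinitesimal character is $\mu+\rho+ty^{-1}\rho$. If $P$ is the
projective cover of $L(\mu)$ in $\cO_A$, we obtain an exact functor
$\V=\Hom(P,-)$ to $A\otimes_{\mathbb R}R$-modules, with
$\V\Delta_y\cong\V\nabla_y\cong A_y$.
\end{Notation}

\begin{Proposition}\label{V}
\begin{enumerate}
\item Let each of $M,N$ have a $\Delta$- or a $\nabla$-flag. If $N$ has a
$\Delta$-flag or $M$ has a $\nabla$-flag, then
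$\Hom(M,N)\to\Hom(\V M,\V N)$ is bijective.
\item For $M$ with a $\Delta$-flag there is a natural isomorphism
$\V M\otimes_{R^s}R\cong\V\theta_sM$.
\end{enumerate}
\end{Proposition}

\begin{Remark}
These properties go back to Soergel \cite{S1}; deformed versions are in
\cite{F2,S3}. Over $A$ they have short proofs, which we include.
\end{Remark}

\begin{proof}
(1) Both sides are torsion free, and by semisimplicity the map is bijective
over $Q$. So it suffices to show that $\V f$ is nonzero modulo $t$ whenever
$f:M\to N$ is. The image of $M/tM\to N/tN$ contains $L(\mu)$ if $N$ has a
$\Delta$-flag, and maps onto $L(\mu)$ if $M$ has a $\nabla$-flag. In either
case $\V$ does not kill it.

(2) Write $\theta=\theta_s$, and let $P'$ be the projective cover of
$L(\omega)$ on the $s$-wall. Adjunction and \ref{facts}(4) give
$P\cong\tout P'$, so $\V=\Hom(P',\ton-)$. The unit
$\mathrm{id}\to\ton\tout$ thus yields a natural map $u:\V M\to\V\theta M$. It
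is $R^s$-linear: over $Q$ it suffices to check this for $M=\Delta_y$, and
$R^s$ acts in the same way on $A_y$ and $A_{ys}$. So $u$ extends to a natural
map $\V M\otimes_{R^s}R\to\V\theta M$. By exactness we need only show that it
is bijective for $M=\Delta_y$.

For $z\in\{y,ys\}$, an isomorphism $\ton\Delta_y\cong\ton\Delta_z$ is adjoint
to a map $f_z:\theta\Delta_y\to\Delta_z$ such that $\V f_z\circ u$ is
bijective. These two maps embed $\V\theta\Delta_y$ in $A_y\oplus A_{ys}$, and
we may assume $u(1)=(1,1)$. The root of $s$ acts on the two summands by
opposite nonzero complex multiples of $t$, so $(1,1)$ generates a submodule
of colength one. If $\V\theta\Delta_y$ were all of $A_y\oplus A_{ys}$, then
(1) would give $\theta\Delta_y\cong\Delta_y\oplus\Delta_{ys}$. But by
adjunction $\theta\Delta_y$ does not map onto the simple quotient of the
higher of these two Verma modules. So $u(1)$ generates $\V\theta\Delta_y$.
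Our map is then a surjection between free $A$-modules of rank two.
\end{proof}

\begin{Remark}\label{eps}
From now on we describe modules with $\Delta$-flag and their morphisms
through $\V$, and omit $\V$ from the notation. Exactness still refers to
$\cO_A$. Multiplication $m\otimes f\mapsto mf$ is a natural map
$\varepsilon:\theta_sM\to M$. For $M=\Delta_x$ it generates the rank one
module $\Hom(\theta_s\Delta_x,\Delta_x)$, since $\V\varepsilon$ is onto. If
$xs>x$, then \ref{facts}(4) therefore gives an exact sequence
\begin{equation}\label{ses}
0\to\Delta_{xs}\to\theta_s\Delta_x\xrightarrow{\ \varepsilon\ }\Delta_x\to0 .
\end{equation}
If $M=\theta_sN$, then $\varepsilon$ has the section
$n\otimes f\mapsto(n\otimes1)\otimes f$. By naturality $\varepsilon$ also has
a section when $M$ is a direct summand of some $\theta_sN$.
\end{Remark}

\section{Complexes of Hermitian lattices}

\begin{Definition}\label{pure}
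Complex conjugation acts on $A$, fixing $t$. A \emph{Hermitian lattice} is a
free $A$-module $N$ of finite rank with an $A$-valued Hermitian form which is
nondegenerate over $Q$. Let $F^k$ be the image in $N/tN$ of
$\{n\mid(n,N)\subset t^kA\}$. Then $t^{-k}(\;,\;)$ induces a nondegenerate
form on $\gr^kN=F^k/F^{k+1}$. We call $N$ \emph{pure of weight $w$} if
$\gr^kN=0$ for $k\not\equiv w \pmod 2$, and $\gr^kN$ is definite of sign
$(-1)^{(w-k)/2}$ for $k\equiv w\pmod 2$. The zero space counts as definite
of either sign.

Every Hermitian lattice has an orthogonal basis with $(e,e)=\pm t^{k(e)}$. We
call $k(e)$ the \emph{order} of $e$. The vectors of order $k$ give a basis of
$\gr^kN$.
\end{Definition}

\begin{Proposition}\label{key}
Let $N^0\to N^1\to\cdots$ be a bounded complex of Hermitian lattices whose
differential $d$ has an adjoint $d^*$ over $A$. Suppose that
\begin{enumerate}
\item $dd^*+d^*d=ct$ for a real number $c>0$;
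\item $d^*:N^1\to N^0$ is surjective;
\item $N^j$ is pure of weight $w-j$ for all $j\ge1$.
\end{enumerate}
Then $N^0$ is pure of weight $w$, we have $\gr^0N^0=0$, and
\[
\sum_{j,k}(-v)^jv^k\dim\gr^kN^j=0 .
\]
\end{Proposition}

\begin{proof}
Fix orthogonal bases. Let $E^j_k\cong\gr^kN^j$ be the complex span of the
basis vectors of order $k$ in $N^j$, and put $E^j=\bigoplus_kE^j_k$.

\emph{Leading terms.} Adjoin $\tau=\sqrt t$, fixed by conjugation, and
replace each $e$ by $\tau^{-k(e)}e$, so that the forms get constant matrices.
Let $p\in A$ be the original entry of $d$ from a vector of order $k$ to one
of order $k'$. Then $\pm\bar p\,t^{k'-k}$ is an entry of $d^*$, so it lies in
$A$ too. The rescaled entry $p\tau^{k'-k}$ is therefore divisible by
$\tau^{|k'-k|}$, and as a function of $\tau$ it has the parity of $k'-k$. In
the rescaled bases we thus have
\[
d=d_0+\tau(d_-+d_+)+O(\tau^2),
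\]
with constant matrices $d_0,d_-,d_+$ which change the order by $0,-1,+1$.

For $j\geq1$ the map $d_0$ vanishes on $E^j$ by parity. On $E^0$ condition
(1) gives $d_0^*d_0=0$. As each $E^1_k$ is definite, $d_0$ vanishes there
too. The coefficients of $\tau^2$ in $d^2=0$ and in (1) now give $d_-^2=0$
and
\begin{equation}\label{lead}
(d_-+d_+)(d_-+d_+)^*+(d_-+d_+)^*(d_-+d_+)=c .
\end{equation}
In particular $d_-+d_+$ is injective on $E^0$. Hence $E^0_k=0$ unless
$k\equiv w\pmod2$.

\emph{Change of signs.} Multiply the form on $E^j_k$ by $(-1)^{(w-j-k)/2}$,
and write $\dagger$ for the new adjoints. Now $E^j$ is positive definite for
$j\ge1$, and we want the same for $E^0$. Since $d_-$ preserves $j+k$ and
$d_+$ raises it by two, $d_-^\dagger=d_-^*$ and $d_+^\dagger=-d_+^*$. The
part of \eqref{lead} which preserves the order reads
\begin{equation}\label{Lambda}
\Lambda:=d_-d_-^\dagger+d_-^\dagger d_-=c+d_+d_+^\dagger+d_+^\dagger d_+ .
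\end{equation}
The operator $\Lambda$ commutes with $d_-$ and with $d_-^\dagger$.

\emph{Positivity.} We argue by induction on $k$, and suppose that $E^0_m$ is
positive definite for all $m<k$. As $d_+^\dagger E^1_m\subset E^0_{m-1}$, the
right side of \eqref{Lambda} shows that $\Lambda$ is positive definite on
$E^1_m$ for $m<k$. We claim that
\begin{equation}\label{onto}
E^0_k=d_-^\dagger E^1_{k-1}.
\end{equation}
Use the original bases to identify $N^j/tN^j$ with $E^j$. By the
divisibilities above and $d_0=0$, the reduction of $d^*$ modulo $t$ strictly
raises the order, and its component raising it by one is $d_-^\dagger$. Given
$0\neq n\in E^0_k$, use (2) to write $n\equiv d^*u\pmod t$ with
$u=u_m+u_{m+1}+\cdots$, $u_i\in E^1_i$, and $m$ as large as possible. Then
$m\le k-1$. If $m<k-1$, we have $d_-^\dagger u_m=0$, so
$u_m=d_-^\dagger u'$ for $u'=d_-\Lambda^{-1}u_m\in E^2_{m-1}$. Replacing $u$
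by $u-d^*u'$ would increase $m$. So $m=k-1$ and $n=d_-^\dagger u_m$, which
proves \eqref{onto}.

On $E^1_{k-1}$ the self-adjoint operator $b=d_-d_-^\dagger$ commutes with
$\Lambda$ and satisfies $b^2=\Lambda b$. Therefore
\[
(n,n)=(bu_m,u_m)=(\Lambda^{-1}bu_m,bu_m)\ge0 .
\]
Being nondegenerate, the form on $E^0_k$ is positive definite. This completes
the induction and shows that $N^0$ is pure of weight $w$.

Since $E^1_{-1}=0$, equation \eqref{onto} gives $E^0_0=0$. Finally,
\eqref{Lambda} now shows that $\Lambda$ is invertible everywhere, so the
complex $(E,d_-)$ is exact. It splits according to the value of $j+k$, and
the Euler characteristics of the pieces give the last assertion.
\end{proof}

\begin{Remark}
The method is in the tradition of Kostant's Laplacian \cite{Ko} and of the
lemma of Deligne and Saito on polarized Lefschetz modules with a
differential, for which see \cite{GN}. There positivity is given on a whole
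complex. Here it is deduced for the first term from the others.
\end{Remark}

\section{Polarized tilting modules}

\begin{Definition}
A \emph{polarization} of a tilting module $M$ is a unimodular Hermitian form
$\langle\;,\;\rangle$ on the $A$-module $\V M$ for which $R$ acts by
self-adjoint operators. We write $-M$ for $M$ with the opposite form. By
Proposition \ref{V}, every morphism $f$ of polarized tilting modules has an
adjoint morphism $f^*$. We polarize $K_e=\Delta_e=A_e$ by
$\langle1,1\rangle=1$.
\end{Definition}

\begin{Remark}
Let $s\in W$ be a simple reflection with positive root $\alpha$. Put
$\theta=\theta_s$ and $\partial f=(f-sf)/\alpha$. If $M$ is polarized, we
polarize $\theta M=(M\otimes1)\oplus(M\otimes\alpha)$ by
\[
\langle m\otimes f,m'\otimes f'\rangle=\langle m\,\partial(ff'),m'\rangle .
\]
This form is unimodular, since the two summands are isotropic and pair by
$2\langle\;,\;\rangle$. We have $\theta(g)^*=\theta(g^*)$ for every morphism
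$g$. Pairing with $m'\otimes1$ and $m'\otimes\alpha$ shows that
$\varepsilon^*m=\frac12(m\alpha\otimes1+m\otimes\alpha)$. So $\varepsilon^*$
is natural, $\varepsilon\varepsilon^*=\alpha$, and
$\varepsilon^*\varepsilon=\frac12(\theta(\alpha)+\alpha)$. Here
$\theta(\alpha)$ denotes $\theta$ applied to the endomorphism $\alpha$ of
$M$. Any $\nu\in\mathfrak h^*_{\mathbb R}$ is the sum of an $s$-invariant
element and $a\alpha/2$, where $a=\langle\nu,\alpha^\vee\rangle$. Hence
\begin{equation}\label{dots}
a\,\varepsilon\varepsilon^*=\nu-s\nu\ \text{ on }M,\qquad
a\,\varepsilon^*\varepsilon=\theta(\nu)-s\nu\ \text{ on }\theta M .
\end{equation}
\end{Remark}

\begin{Notation}
For a tilting module $M$ put
\[
M(y)=\Hom(\Delta_y,M)=\{m\in M\mid m\nu=t(y\nu|\rho)m\text{ for all }\nu\}.
\]
If $M$ is polarized, we equip $M(y)$ with the form
$(m,m')_y=(-t)^{-l(y)}\langle m,m'\rangle$.
\end{Notation}

\begin{Lemma}\label{local}
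Let $M$ be polarized.
\begin{enumerate}
\item If $xs>x$ and $M(xs)=0$, then $(\theta_sM)(xs)$ is isometric to $M(x)$
with its form multiplied by a positive real number.
\item $M(y)$ is a Hermitian lattice, and its filtration \ref{pure} is the
Andersen filtration.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The number $c=(x\alpha|\rho)$ is positive, and $(\theta_sM)(xs)$ consists
of the elements $m\otimes(\alpha-ct)$ with $m\in M(x)$. Now use
$\partial((\alpha-ct)^2)=-4ct$.

(2) The form is nondegenerate over $Q$, since distinct eigenspaces of $R$ are
orthogonal. By Proposition \ref{V} and unimodularity, the maps
$M\to\nabla_y$ are the $\langle-,m\rangle$ with $m\in M(y)$. Hence the
Andersen pairing is $p_y^{-1}\langle\;,\;\rangle$, where $p_y=\V(\can)\in A$
is nonzero and independent of $M$. To find $p_y$, take
$M=\theta_{s_r}\cdots\theta_{s_1}K_e$ for a reduced expression
$y=s_1\cdots s_r$. Its highest weight is $y\cdot\mu$, with multiplicity one,
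so its Andersen pairing at $y$ is perfect of rank one. By (1), so is
$(\;,\;)_y$. Thus $p_y$ is $t^{l(y)}$ times a unit.
\end{proof}

\begin{Remark}\label{mult}
Write $[M]_y=\gr^0M(y)$. This is an additive functor of the tilting module
$M$. For polarized modules it carries a nondegenerate form and respects
adjoints. Looking at the highest weight space gives $[K_y]_y=\C$.

For $x\ne y$ we have $[K_x]_y=0$. Otherwise $\can$ factors as
$\Delta_y\to K_x\to\nabla_y$. By \ref{facts}(2) and (3) these maps come from
maps $K_y\to K_x\to K_y$. Their composite is bijective in the highest weight,
so it is a unit of the local ring $\End K_y$, which is impossible.

By Krull--Schmidt, $\dim[M]_y$ is therefore the multiplicity of the summand
$K_y$ in $M$, and $\End M$ modulo its radical is $\prod_y\End_\C[M]_y$.
\end{Remark}

\begin{Definition}
A polarized tilting module $M$ is \emph{pure of weight $w$} if $M(y)$ is pure
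of weight $w-l(y)$ for every $y\in W$. In that case $-M$ is pure of weight
$w\pm2$.
\end{Definition}

\begin{Lemma}\label{split}
Let $M$ be polarized.
\begin{enumerate}
\item Let $f:E\to M$ be a morphism of polarized tilting modules such that the
form on each $[M]_z$ pulls back to a nondegenerate form on $[E]_z$. Then $f$
is injective, and $M=fE\oplus(fE)^\perp$ is a decomposition into polarized
tilting modules.
\item Suppose that each $K_z$ occurring in $M$ has been given a polarization
which is pure of weight $l(z)$. Then $M$ is an orthogonal sum of modules
$\pm K_z$. In particular $M$ is pure of weight $w$, provided that each
nonzero $[M]_z$ has $l(z)\equiv w\pmod2$ and is definite of sign
$(-1)^{(w-l(z))/2}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) By \ref{mult}, $f^*f$ is invertible, and $f(f^*f)^{-1}f^*$ is a
self-adjoint idempotent.

(2) Choose $f:K_z\to M$ sending a unit vector of $[K_z]_z$ to a vector of
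square $\pm1$. Then $\pm f^*f\equiv1$ modulo the radical of the finite
$A$-algebra $\End K_z$. The binomial series for $(\pm f^*f)^{-1/2}$ converges
to a self-adjoint element, and $f(\pm f^*f)^{-1/2}$ embeds $\pm K_z$
isometrically in $M$. Split it off and repeat.
\end{proof}

\section{Polarized resolutions of Verma modules}\label{res}

\begin{Notation}
We use the Hecke algebra of $W$ as in \cite{S2}. It has the basis $H_y$, with
$H_xH_s=H_{xs}$ for $xs>x$. The element
$\uH_x=\sum_{y,i}h^i_{y,x}v^iH_y$ is the unique self-dual element of
$H_x+\sum_yv\mathbb Z[v]H_y$, and it involves only $y\le x$. We have
$\uH_s=H_s+v$, and $\uH_z\uH_s=(v+v^{-1})\uH_z$ if $zs<z$. For a tilting
module $M$ and a bounded complex $C$ of tilting modules put
\[
\ch M=\sum_{y,k}\dim\gr^kM(y)\,v^kH_y,\qquad \chi(C)=\sum_j(-v)^j\ch C^j .
\]
At $v=1$ the coefficients of $\ch M$ are the Verma multiplicities of $M$.
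Finally put
\[
\Omega_x=t(\rho|\rho)-x^{-1}\rho\ \in A\otimes_{\mathbb R}R .
\]
This element acts on $M(y)$ by the scalar
\begin{equation}\label{eigen}
t\,(\rho-yx^{-1}\rho\,|\,\rho)=\tfrac12\,|\rho-yx^{-1}\rho|^2\,t ,
\end{equation}
which is a positive multiple of $t$ unless $y=x$.
\end{Notation}

\begin{Theorem}\label{induction}
The modules $K_x$ can be polarized so that the following holds for all
$x\in W$.
\begin{enumerate}
\item $K_x$ is pure of weight $l(x)$, and $\ch K_x=\uH_x$.
\item If $x=x's>x'$, then $\theta_sK_{x'}$ is pure of weight $l(x)$, and
$\ch\theta_sK_{x'}=\uH_{x'}\uH_s$.
\item There is a resolution $0\to\Delta_x\to C^0\to C^1\to\cdots$ by
polarized tilting modules, with $C^0=K_x$, such that $C^j$ is pure of weight
$l(x)-j$ and has only summands $K_z$ with $l(z)\le l(x)-j$, and such that
\[
dd^*+d^*d=\Omega_x,\qquad\chi(C)=H_x .
\]
\end{enumerate}
\end{Theorem}

\begin{Remark}
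Part (1) is Theorem \ref{main} for regular weights. The resolution is the
counterpart of a minimal Rouquier complex \cite{Ro}, and its exactness
corresponds to a result of \cite{LW}. Homotopies between left and right
multiplication on Rouquier complexes are well known, see for example
\cite{GH}. We need the homotopy to be the adjoint of the differential.
\end{Remark}

\begin{proof}
For $x=e$ take $C=K_e$. Assume the theorem for all elements of length at most
$n$. Let $l(x)=n$ and $xs>x$, let $C$ be the resolution of $\Delta_x$, and
put $\theta=\theta_s$. We prove (2) for $\theta K_x$, and construct a
polarization of $K_{xs}$ and a resolution satisfying (1) and (3). For each
element of length $n+1$ we then keep any one of the choices so obtained.
Congruences between integers are modulo two.

\emph{Step 1: the cone.} The number
$a=\langle x^{-1}\rho,\alpha^\vee\rangle$ is positive because $xs>x$. Form
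the orthogonal sums $\tilde C^j=\theta C^j\oplus C^{j-1}$, with differential
and adjoint
\begin{align*}
d(m,m')&=(\theta(d)m,\ \sqrt a\,\varepsilon m-dm'),\\
d^*(m,m')&=(\theta(d^*)m+\sqrt a\,\varepsilon^*m',\ -d^*m').
\end{align*}
By \eqref{ses} and the exactness of $\theta$, the complex $\tilde C$ resolves
$\Delta_{xs}$. The mixed terms of $dd^*+d^*d$ cancel, as $\varepsilon$ and
$\varepsilon^*$ are natural. The diagonal terms are
$\theta(\Omega_x)+a\varepsilon^*\varepsilon$ and
$\Omega_x+a\varepsilon\varepsilon^*$. So \eqref{dots}, with $\nu=x^{-1}\rho$,
gives
\[
dd^*+d^*d=\Omega_{xs}\quad\text{on }\tilde C .
\]
The Verma subquotients $\Delta_y$ of $\theta K_z$ have $l(y)\le l(z)+1$.
Hence the summands $K_z$ of $\tilde C^j$ have $l(z)\le n+1-j$.

\emph{Step 2: the terms of the cone.} By Lemma \ref{split}(2) we may write
$C^j=U^j\oplus D^j$ orthogonally, where $U^j$ collects the summands
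$\pm K_z$ with $zs>z$ and $D^j$ those with $zs<z$. Note that $D^0=0$. Then
\[
\tilde C^j=\theta D^j\oplus B^j,\qquad B^j=\theta U^j\oplus C^{j-1}.
\]
For $j\ge1$ the summands of $U^j$ have $l(z)<n$. So (2) applies to them, and
$B^j$ is pure of weight $n+1-j$.

If $zs<z$, then $\ch K_z=\uH_z$ shows that $\Delta_y$ and $\Delta_{ys}$ occur
equally often in $K_z$. Comparing Verma multiplicities gives
$\theta D^j\cong D^j\oplus D^j$ as tilting modules. Such a $K_z$ is also a
summand of $\theta K_{zs}$, by its highest weight. So by \ref{eps} the map
$\varepsilon:\theta D^j\to D^j$ has a section
$\sigma:D^j\to\theta D^j\subset\tilde C^j$.

The summands of $D^j$ have $l(z)\equiv n-j$, and for $j\ge1$ those of $B^j$
have the other parity. For $j\ge1$ there are thus two cases:
\begin{enumerate}
\item[(a)] If $l(z)\equiv n-j$, then $[\tilde C^j]_z=[\theta D^j]_z$ has
dimension $2\dim[D^j]_z$.
\item[(b)] Otherwise $[\tilde C^j]_z=[B^j]_z$ is definite of sign
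$(-1)^{(n+1-j-l(z))/2}$.
\end{enumerate}

\emph{Step 3: removing a contractible summand.} Put $D=\bigoplus_jD^j$ and
consider
\[
g=(\sigma,\ d\sigma,\ d^*\sigma,\ dd^*\sigma):D^{\oplus4}\to\tilde C .
\]
We check the hypothesis of Lemma \ref{split}(1). On $[\tilde C]_z$ the
element $\Omega_{xs}$ acts by zero, so there $dd^*=-d^*d$. For
$u,u'\in[D^j]_z$ put
\[
q_j(u,u')=(d\sigma u,d\sigma u')_z=-(d^*\sigma u,d^*\sigma u')_z .
\]
If $[D^j]_z\neq0$, then $[\tilde C^{j+1}]_z$ falls under (b). The component
of $d\sigma u$ in $[C^j]_z$ is $\sqrt a\,u$, so $d\sigma$ is injective. Hence
$q_j$ is definite of sign $(-1)^{(n-j-l(z))/2}$.

If $l(z)\equiv n-j$, only $\sigma$ and $dd^*\sigma$ contribute to
$[\tilde C^j]_z$. Otherwise only $d\sigma$ and $d^*\sigma$ do. The form pulled
back by $g$ is accordingly
\[
\begin{pmatrix}*&-q_j\\-q_j&0\end{pmatrix}
\qquad\text{or}\qquad
\begin{pmatrix}q_{j-1}&0\\0&-q_{j+1}\end{pmatrix},
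\]
where the zeros come from $d^2=0$ and $dd^*=-d^*d$. Both are nondegenerate.
So $g$ is injective, and its image $G$ gives an orthogonal decomposition
$\tilde C=G\oplus C'$ in each degree.

The submodule $G$ is stable under $d$. It is also stable under $d^*$, since
$d^*d\sigma=\sigma\Omega_{xs}-dd^*\sigma$ and
$d^*dd^*\sigma=d^*\sigma\Omega_{xs}$. Therefore $C'=G^\perp$ is stable under
$d$ and $d^*$. The complex $G$ is contractible, because $d$ maps $\sigma D$
and $d^*\sigma D$ isomorphically onto $d\sigma D$ and $dd^*\sigma D$. So $C'$
still resolves $\Delta_{xs}$, and $dd^*+d^*d=\Omega_{xs}$ holds on it.

Let $j\ge1$. In case (a), $[G^j]_z$ is all of $[\tilde C^j]_z$ by dimension,
so $[C'^j]_z=0$. In case (b), $[C'^j]_z$ is definite of the sign stated
there. By Lemma \ref{split}(2), $C'^j$ is pure of weight $n+1-j$. In degree
zero we have $G^0=d^*\sigma D^1\cong D^1$, with the form $-q_1$ on $[G^0]_z$.
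The same lemma shows that $G^0$ is pure of weight $n+1$.

\emph{Step 4: the term of degree zero.} Let $y\ne xs$. By \ref{facts}(2),
applying $\Hom(-,\nabla_y)$ to the resolution $C'$ of $\Delta_{xs}$ gives an
exact complex. The polarizations identify it, antilinearly, with
$(C'(y),d^*)$. In particular $d^*:C'^1(y)\to C'^0(y)$ is onto. By
\eqref{eigen}, Proposition \ref{key} applies to $C'(y)$ with $w=n+1-l(y)$. It
shows that $C'^0(y)$ is pure of this weight, that $[C'^0]_y=0$, and that
$H_y$ does not occur in $\chi(C')$.

At $y=xs$ the lattices $G^0(y)$ and $C'^j(y)$ for $j\ge1$ vanish, for reasons
of length. So $C'^0(xs)=(\theta K_x)(xs)$, which by Lemma \ref{local}(1) has
rank one and a positive unimodular form.

Together with \ref{mult} this proves that $C'^0\cong K_{xs}$, that $C'^0$ is
pure of weight $n+1$, and that
\[
\chi(C')=H_{xs},\qquad\ch K_{xs}\in H_{xs}+\sum_yv\mathbb Z[v]H_y .
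\]
We give $K_{xs}$ the polarization of $C'^0$. Then (3) holds, and
$\theta K_x=C'^0\oplus G^0$ is pure of weight $n+1$.

\emph{Step 5: characters.} By Steps 2 and 3 and the inductive hypothesis,
\begin{align*}
\chi(\tilde C)&=\ch\theta K_x
+\sum_{j\ge1}(-v)^j\bigl((\ch U^j)\uH_s+2\ch D^j\bigr)-vH_x,\\
\chi(G)&=\sum_{j\ge1}(-v)^j(2-v-v^{-1})\ch D^j .
\end{align*}
Subtract, and use $(v+v^{-1})\ch D^j=(\ch D^j)\uH_s$ together with
$\sum_{j\ge1}(-v)^j\ch C^j=H_x-\uH_x$. This gives
\[
H_{xs}=\chi(C')=\ch\theta K_x+(H_x-\uH_x)\uH_s-vH_x
=\ch\theta K_x-\uH_x\uH_s+H_{xs}.
\]
So $\ch\theta K_x=\uH_x\uH_s$, which completes (2). It follows that
$\ch K_{xs}=\uH_x\uH_s-\ch D^1$ is self-dual. By Step 4 it is $\uH_{xs}$.
\end{proof}

\section{Singular weights}\label{sing}

\begin{Notation}
Let $\omega$ be any antidominant weight. Choose a regular antidominant $\mu$
with $\mu-\omega$ integral, and let $\ton,\tout$ be as in \ref{facts}(4). The
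symbols $\Delta_y,\nabla_y,K_y$ still refer to $\mu$.
\end{Notation}

\begin{Lemma}\label{out}
If $x$ is longest in $xW_\omega$, then $\tout K_A(x\cdot\omega)\cong K_x$.
\end{Lemma}

\begin{proof}
Since $\ch K_x=\uH_x$, the multiplicity of $\Delta_y$ in $K_x$ depends only
on $yW_\omega$ and vanishes unless $y\le x$. Put $r=|W_\omega|$. Comparing
multiplicities gives $\tout\ton K_x\cong K_x^{\oplus r}$. The tilting module
$\ton K_x$ has highest weight $x\cdot\omega$ with multiplicity $r$, so it has
$K_A(x\cdot\omega)^{\oplus r}$ as a summand. Thus the nonzero module
$(\tout K_A(x\cdot\omega))^{\oplus r}$ is a summand of $K_x^{\oplus r}$, and
Krull--Schmidt gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove the version in \ref{anti}. Let $M$ be a tilting module in the block
of $\omega$, and let $y$ be longest in $yW_\omega$. Adjunction gives
isomorphisms
\begin{align*}
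\Hom(\Delta_A(y\cdot\omega),M)&\cong\Hom(\Delta_y,\tout M),
&\varphi&\mapsto\tout(\varphi)\,\eta,\\
\Hom(M,\nabla_A(y\cdot\omega))&\cong\Hom(\tout M,\nabla_y),
&\psi&\mapsto\eta'\,\tout(\psi),
\end{align*}
where $\eta:\Delta_y\to\tout\Delta_A(y\cdot\omega)$ and
$\eta':\tout\nabla_A(y\cdot\omega)\to\nabla_y$ do not depend on $M$. Define
$c_y\in A$ by $\eta'\,\tout(\can)\,\eta=c_y\can$. Under these isomorphisms
the Andersen pairing of $\tout M$ is $c_y$ times that of $M$.

For $M=K_A(y\cdot\omega)$ both pairings are perfect of rank one, by Lemma
\ref{out}. So $c_y$ is a unit, and the two Andersen filtrations correspond
for every $M$. Now take $M=K_A(x\cdot\omega)$. By Lemma \ref{out} and Theorem
\ref{induction}(1),
\[
\dim\gr^i\Hom(\Delta(y\cdot\omega),K(x\cdot\omega))
=\dim\gr^iK_x(y)=h^i_{y,x}.\qedhere
\]
\end{proof}

\end{document}
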